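\documentclass{amsart}
\usepackage{amssymb}
\usepackage{latexsym}

\newtheorem{teor}{Theorem}[section]
\newtheorem{cor}[teor]{Corollary}
\newtheorem{lema}[teor]{Lemma}
\newtheorem{prop}[teor]{Proposition}
\newtheorem{defn}[teor]{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\ga}{\mathfrak{a}}
\newcommand{\gp}{\mathfrak{p}}
\newcommand{\gl}{\mathfrak{l}}
\newcommand{\qbar}{\bar\Q}
\newcommand{\N}{\mathrm{N}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\df}{\operatorname{def}}
\newcommand{\adeg}{\widehat{\deg}\,}
\newcommand{\la}{\lessapprox}
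\newcommand{\gap}{\gtrapprox}

\begin{document}

\title[Quaternion algebras acting on abelian surfaces]{How many quaternion algebras act on abelian surfaces over a number field?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{11G18, 14G35, 14G40}
\keywords{Abelian surface, endomorphism, Shimura curve, Heegner point}

\begin{abstract}
Let $K$ be a number field. We show that only finitely many quaternion algebras occur as the algebra of $K$-endomorphisms of an absolutely simple abelian surface over $K$. More precisely, every $K$-rational point on a Shimura curve of large discriminant is a CM point. The canonical characters at the ramified primes would tie any other point to a Heegner point, and we rule this out by an equivariant form of Vojta's inequality.
\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be an absolutely simple abelian surface over a number field $K$, and assume that $B=\End_K(A)\otimes\Q$ is not commutative. Then $B$ is an indefinite division quaternion algebra over $\Q$, determined by its reduced discriminant $D$. Up to isogeny, $A$ defines a $K$-rational point without complex multiplication (CM) on the Shimura curve $X_D$ attached to a maximal order $\cO\subset B$.

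Coleman's conjecture (cf.\,\cite{BFGR}) predicts that $D$ is bounded. Rotger \cite{Ro} studied it for modular abelian varieties. He calls $(\cO,R,K)$ a {\em modular triplet} if there is such a variety $A/\Q$ with $\End_\Q(A)\simeq R$ and $\End_K(A)\simeq\cO$, where $K$ is the field of definition of the endomorphisms. In the quaternionic case $K$ is imaginary quadratic. He found necessary conditions on these triplets by means of the Galois action on the torsion at the primes which ramify in $B$.

That method goes back to Jordan \cite{Jo}. It proves that $X_D(K)$ is empty for large $D$ when $K$ is imaginary quadratic of class number greater than one (Jordan when $K$ splits $B$, Arai \cite{Ar1} in general). It gives criteria for emptiness over other fields \cite{Ar2}, \cite{Ma}. But if $K$ contains the Hilbert class field of an imaginary quadratic field, then $X_D(K)$ contains CM points for infinitely many $D$, and these satisfy every congruence that the method produces. This is the situation in all the examples of \cite[Table 1]{Ro}, where $K$ has discriminant $-3$, $-4$ or $-7$. Parent and Yafaev \cite{PY} showed that all rational points are special on certain Atkin--Lehner quotients, using a quotient of rank zero of the Jacobian. Our main result covers all number fields.

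\begin{teor}\label{main}
For every number field $K$ there is an effectively computable constant $D(K)$ such that, if $D>D(K)$, every point of $X_D(K)$ is a CM point.
\end{teor}

\begin{cor}\label{coleman}
Let $K$ be a number field.
\begin{enumerate}
\item[(i)] Only finitely many quaternion algebras are isomorphic to $\End_K(A)\otimes\Q$ for an absolutely simple abelian surface $A/K$.
\item[(ii)] There are only finitely many modular triplets $(\cO,R,K)$ of dimension two in which $\cO$ is a maximal order of a division quaternion algebra.
\end{enumerate}
\end{cor}

Coleman's conjecture also asks for a bound depending only on $[K:\Q]$, and concerns all dimensions. We do not prove this.

We deduce Theorem \ref{main} from a criterion of the same shape as \cite[Theorem 1.2 (iii)]{Ro}.

\begin{defn}
A prime $\ell\nmid 6D$ is auxiliary for $(K,D)$ if $\ell\le D^{1/7}$, $\ell$ splits completely in $K$, and $(\frac{-\ell}{p})=1$ for some odd prime $p\mid D$.
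\end{defn}

\begin{teor}\label{crit}
Let $K/\Q$ be Galois. If $D$ is sufficiently large in terms of $K$ and $(K,D)$ has an auxiliary prime, then every point of $X_D(K)$ is a CM point.
\end{teor}

Auxiliary primes exist for all large $D$ by the following recent theorem:
\begin{equation}\label{QRH}
\text{\em no Hecke $L$-function of finite order vanishes for }\mathrm{Re}(s)>7/8.
\end{equation}
For arbitrary number fields this is the main theorem of Liu \cite{Li}, which follows \cite{OA} and \cite{CT}. These are preprints. We use (\ref{QRH}) only to pass from Theorem \ref{crit} to Theorem \ref{main}, where any fixed half-plane would do.

Let us describe the proof of Theorem \ref{crit}. In Section \ref{can} we show that the canonical characters of a point of $X_D(K)$ agree, up to order $12$, with those of a CM point. The two points lift to points $P$ and $x$ on a covering $Y$ of $X_D$ with Galois group $G$ of order about $D$. By Kolyvagin's method, the components of $P$ and $x$ in the Jacobian are proportional wherever those of $x$ are nonzero. Hence some Hecke operator moves $x$ to a vector which is correlated with $P$. Vojta's inequality \cite{Vo} forbids such a correlation when both points have large height. Here $x$ has small height, but we can apply his method at all the points $(\gamma x,\gamma P)$, $\gamma\in G$, at once, and the resulting factor $\#G$ compensates for this. This is done in Sections \ref{cov} and \ref{voj}. Section \ref{hee} supplies the information on Heegner points, and Section \ref{last} concludes.

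The use of a small point and a group action in an effective argument is the idea of Bombieri's equivariant Thue--Siegel principle \cite{Bo}. For other height bounds based on Mumford's inequality, see \cite{Pa} and \cite{GP}. Turcas \cite{Tu} derives related uniformity statements for elliptic curves from the Bombieri--Lang conjecture, a proof of which has been announced (cf.\,\cite[\S 1.4]{Tu}). We make no use of that conjecture.

\section{Canonical characters over number fields}\label{can}

Fix a Galois number field $K$. All implied constants may depend on $K$, and $D$ is large in terms of $K$. We write $a\la b$ if $a\ll_\varepsilon D^\varepsilon b$ for every $\varepsilon>0$. Thus $c^{\omega(D)}\la1$ for fixed $c$, where $\omega(D)$ is the number of primes dividing $D$.

For $p\mid D$, let $\gp$ be the two-sided ideal of $\cO$ of reduced norm $p$, and let $k_p=\cO/\gp\simeq\F_{p^2}$. If $\cO$ acts on an abelian surface $A/\qbar$, then $A[\gp]$ is a line over $k_p$. Assume that $A$ defines a non-CM point of $X_D(K)$. Its only $\cO$-linear automorphisms are $\pm1$, so the Galois action on $A[\gp]$ gives a character
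$$\alpha_p:G_K\longrightarrow k_p^*/\{\pm1\}.$$
We recall the following facts (cf.\,\cite{Jo}, \cite[\S\S 2, 3]{Ro}, \cite{RV}).

(a) The surface has a model over every extension of $K$ which splits $B$, with potential good reduction. Elements of inertia at $\ell$ act on the Tate modules prime to $\ell$ with order dividing $12$. In particular $\alpha_p^{12}$ is unramified outside $p$.

(b) Let $\gl$ be a prime of degree one above $\ell\ge5$. There is a model with good reduction over a totally ramified extension of $K_\gl$. Its Frobenius endomorphism $\phi$ is a root of $X^2-tX+\ell$, with $t\in\Z$ and $|t|\le2\sqrt\ell$. Either $t=0$, or $\phi$ generates a split prime of $\Q(\phi)$ and no power of $\phi$ is rational. A prime $p\mid D$, $p\ne\ell$, does not split in $\Q(\phi)$, and $\phi^{12}$ acts on $A[\gp]$ as $\alpha_p^{12}(\gl)$.

(c) Let $p>23$ be unramified in $K$. Embed $k_p$ in the residue field of a prime $\mathfrak P$ of $\qbar$. There is $\mathbf a\in\Z[\Gal(K/\Q)]$, with coefficients between $0$ and $12$, such that $\alpha_p^{12}((\gamma))\equiv\gamma^{\mathbf a}$ mod $\mathfrak P$ for all $\gamma\in K^*$ prime to $p$. This is Raynaud's bound for the tame inertia weights, applied to a model over an unramified extension, together with class field theory.

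The next argument is that of Momose \cite{Mo}; see also \cite{LV} and \cite{Ar1}.

\begin{prop}\label{type}
There is a constant $p_0=p_0(K)\ge23$ with the following property. Write $D=D_0D_1$, where $D_1$ is the product of the primes $p\mid D$ with $p>p_0$. Assume that $(K,D)$ has an auxiliary prime and that $A$ is as above. Then $K$ contains the Hilbert class field of an imaginary quadratic field $M$ in which no prime dividing $D$ splits. For $p\mid D_1$ there is an isomorphism $j_p:\cO_M/p\to k_p$ such that
$$\alpha_p^{12}(\mathfrak b)=j_p(\psi)^{12}\quad\text{whenever $\mathfrak b$ is prime to $p$ and }\N_{K/M}\mathfrak b=(\psi).$$
\end{prop}

{\em Proof. } Fix primes $\gl_1,\gl_2,\dots$, at least two, which represent all ideal classes of $K$ and lie above distinct completely split primes $\ell_i\ge5$. Write $\gl_i^{h_K}=(\gamma_i)$, and let $t_i$ be as in (b). By (b) and (c), $\phi_i^{12h_K}\equiv\gamma_i^{\mathbf a}$ mod $\mathfrak P$, where $\phi_i$ is a root of $X^2-t_iX+\ell_i$ with $\phi_i^{12}\equiv\alpha_p^{12}(\gl_i)$. Both sides range over finite sets depending only on $K$. So for $p>p_0$ they are equal.

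Suppose $t_1=0$. Factoring into primes, we see that all coefficients of $\mathbf a$ are $6$. Then all $t_i$ vanish, and $\alpha_p^{12}(\mathfrak b)=(\N\mathfrak b)^6$ for all $\mathfrak b$ and all $p\mid D_1$. At the auxiliary prime $\ell$, the integer $\phi^{12}+\bar\phi^{12}-2\ell^6$ is divisible by $D_1$ and has absolute value at most $4\ell^6<D_1$. Hence $t=0$ and $\Q(\phi)=\Q(\sqrt{-\ell})$. This contradicts (b).

So $t_1\ne0$, and $M=\Q(\phi_1)=\Q(\phi_1^{12h_K})$ lies in $K$. Factoring again, $\gamma^{\mathbf a}=\iota(\N_{K/M}\gamma)^{12}$ for some $\iota\in\Gal(M/\Q)$. It follows that every $\phi_i$ lies in $M$ and generates $\iota(\N_{K/M}\gl_i)$. Thus all norms of ideals are principal, and the formula holds with $j_p=\iota$ mod $\mathfrak P$. By (b) at $\gl_1$ and $\gl_2$, no divisor of $D$ splits in $M$. $\Box$

\section{The Shimura covering}\label{cov}

In Sections \ref{cov} to \ref{hee} we fix an imaginary quadratic field $M\subset K$ in which no $p\mid D$ splits and every $p\mid D_1$ is inert. Note that $D_0\ll1$.

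Let $\tilde Y/\Q$ be the coarse moduli curve of surfaces $A$ with an action of $\cO$ and an $\F_p$-line in $A[\gp]$ for each $p\mid D_1$ (cf.\,\cite{Sk}). It covers $X_D$ with group $\tilde G=\prod_{p\mid D_1}k_p^*/\F_p^*$, and has good reduction outside $D$. This group permutes the $2^{\omega(D_1)}$ geometric components transitively, with stabilizer $G=\tilde G^2=\prod G_p$. One component is $Y=\Gamma\backslash\cH$, where $\Gamma$ consists of the elements of $\cO$ of norm one which are $\pm1$ mod $\gp$ for each $p\mid D_1$. The group $\Gamma/\{\pm1\}$ is torsion-free. Let $J$ be the Jacobian of $Y$, $g$ its genus and $n=\#G$. Then
$$n=D^{1+o(1)},\qquad g=D^{2+o(1)}.$$

The Hecke operators $T_m$, $(m,D)=1$, and the group $\tilde G$ act on $H^0(\tilde Y,\Omega^1)$ with multiplicity one. Let $\Sigma$ be the set of their eigensystems $\lambda=(\pi,\theta)$. Here $\theta=\prod\theta_p$ is a character of $\tilde G$, and $\pi$ corresponds to a newform of weight two and trivial character which is unramified outside $D$. At $p\mid D$ the representation $\pi_p$ is special if $p\mid D_0$ or $\theta_p^2=1$. Otherwise it is supercuspidal of depth zero, and its Jacquet--Langlands transfer restricts to $\theta_p\oplus\theta_p^{-1}$ on $\cO_p^*$.

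If $\pi$ has CM, it is nowhere special, so its CM field has discriminant dividing $D_1$. At a ramified prime $p$, twisting by the quadratic character interchanges $\theta_p$ and $\theta_p^{-1}$. So $\theta_p$ has order $4$, and takes the value $-1$ on a generator of $G_p$. Counting Hecke characters, there are $\la D^{3/2}$ such $\lambda$.

\subsection*{Heights}
We use Zhang's admissible metrics and adelic line bundles \cite{Zh1}, \cite{Zh2}, \cite{Zh3}. Heights, intersection numbers and sums over places are normalized to be independent of the number field. The {\em distance} between two adelic metrics is $\sum_v\sup|\log(\|\cdot\|_v/\|\cdot\|'_v)|$; metrics differing by constants of sum zero are identified.

Let $\xi=\omega_Y/(2g-2)$ with its admissible metric, which is nef. Let $g_v$ be the admissible Green functions, positive near the diagonal. We identify $y\in Y(\qbar)$ with $y-\xi\in J(\qbar)\otimes\R$, and write $\langle\,,\rangle$ and $|\cdot|$ for the N\'eron--Tate pairing and norm. Then
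\begin{equation}\label{adm}
|y|^2=2g\,h_\xi(y)-\xi^2,\qquad \sum_v g_v(y,y')=h_\xi(y)+h_\xi(y')-\xi^2-\langle y,y'\rangle .
\end{equation}
There are two other metrics on $\omega_Y$. The {\em Petersson metric} is hyperbolic at infinity and comes from a semistable model at the finite places. The {\em Faltings metric} comes from the Hodge bundle by the Kodaira--Spencer isomorphism.

\begin{lema}\label{green}
We have $g_v\ge-b_v$, where $b_v\ge0$, $b_v=0$ for finite $v\nmid D$, and $\sum b_v\la1/g$. The three metrics on $\omega_Y$ are at distance $\la1$ from one another.
\end{lema}

{\em Proof. } Let $v$ be infinite. Traces in $\Gamma$ are integers, so the injectivity radius of $Y$ is bounded below. The first eigenvalue is at least $3/16$, by Selberg and Jacquet--Langlands. The Green function of the hyperbolic probability measure is $g^0=2\pi\int_0^\infty(k_t-1/\mathrm{vol})\,dt$, where $k_t$ is the heat kernel. Using $k_t\ge0$ for $t\ll\log g$ and the spectral gap afterwards, we get $g^0\ge-b$ with $b\asymp(\log g)/g$. Also $g^0=\log^+(1/\mathrm{dist})+O(1)$. The Bergman kernel is bounded, so the admissible measure $\nu$ is at most a constant times the hyperbolic probability measure.

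Let $v\mid p\mid D$. We use the \v Cerednik--Drinfeld uniformization and the description in \cite{Te} of the first, tame, covering of the $p$-adic upper half-plane. They give a semistable model of $Y$ whose dualizing sheaf is pulled back from the integral moduli stack of $X_D$. Its dual graph is the quotient of the $(p+1)$-regular tree by a congruence group with stabilizers of bounded order. The components have genus $O(p^2)$, the edges have length $\asymp1/p$, and there are $\asymp g/p^2$ vertices. The eigenvalues of the adjacency operator other than $\pm(p+1)$ are at most $2\sqrt p$ in absolute value. Let $g^0$ be the Green function of the graph for the stationary measure on the vertices. The same argument, with the random walk, gives $-b\le g^0\le O(1)$ at pairs of vertices, in units of $\log p$. Elsewhere $g^0$ is obtained by bilinear interpolation, plus a nonnegative term $O(1/p)$ for points on the same edge. The admissible measure $\nu$ gives mass $O(p^2/g)$ to a vertex and at most $1/g$ to an edge.

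In both cases $u=\int g^0(\cdot,z)\,d\nu(z)$ is therefore $O(b)$. The Green function of $\nu$ is $g^0(y,y')-u(y)-u(y')+\int u\,d\nu=g^0+O(b)$. At a finite place, $g_v$ is this function plus an intersection multiplicity. This proves the first claim. It also compares the admissible and Petersson metrics, whose ratio is given by the regular part of $g_v$ on the diagonal. The Petersson and Faltings metrics are at distance $O(\log D)$ by \cite{Yu2}. $\Box$

\vspace{0.2cm}

For $\beta\in B$ of positive norm, the image $C$ of $z\mapsto(z,\beta z)$ in $Y\times Y$ is a {\em Hecke curve}. We may take $\beta$ primitive in $\cO$, of norm $mD'$ with $D'\mid D$ and $(m,D)=1$. We call $m$ the level of $C$. The normalization of $C$ is \'etale over both factors, of degree $\deg C=m\prod_{\ell\mid m}(1+1/\ell)$. Two distinct branches of Hecke curves meet only at pairs of CM points.

By a {\em cycle} we mean a real combination $Z=\sum m_CC$ of Hecke curves of degree at most $D^3$. It acts on divisors and on $J$. We call it {\em invariant} if it is fixed by the diagonal action of $G$, and we put $S_k(Z)=\sum|m_C|^k\deg C$.

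Below, $\Lambda\ge4$ is a quantity with $\Lambda\la1$, which we shall enlarge finitely many times, and $\tau=\Lambda/g$. Let $i(y,y')\ge0$ be the sum of $g_v(y,y')$ over the finite $v\nmid D$.

\begin{lema}\label{heights}
\begin{enumerate}
\item[(i)] On the normalization of a Hecke curve of degree at most $D^3$, the two pull-backs of $\xi$ are at distance at most $\tau/2$. Thus $|y|^2$ and $|y'|^2$ differ by at most $\Lambda$ on it.
\item[(ii)] A point $x$ with CM by $\cO_M$ has $|x|^2\le\Lambda$. Moreover $\xi^2\le\tau$.
\item[(iii)] For $y\ne y'$ we have $\langle y,y'\rangle\le(|y|^2+|y'|^2)/2g+\tau-i(y,y')$.
\item[(iv)] For an effective cycle $Z$ we have $|Zy|^2\ll(S_2(Z)+S_1(Z)^2/g)(|y|^2+\Lambda)$, except perhaps at finitely many CM points $y$.
\end{enumerate}
\end{lema}

{\em Proof. } An isogeny of degree $D^{O(1)}$ changes the Faltings metric by $O(\log D)$, which gives (i). The surface attached to $x$ is a product of two elliptic curves with CM by $\cO_M$, so its Faltings height is $O(1)$. This bounds $|x|^2$. Among the Hecke translates of $x$ we find $g$ distinct points $x_i$ with $h_\xi(x_i)\la1/g$. Expanding $|\sum x_i|^2\ge0$ by (\ref{adm}) gives $\xi^2\la1/g$. Part (iii), which is Mumford's inequality, follows from (\ref{adm}). For (iv), expand the square and apply (i) and (iii). $\Box$

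\subsection*{Curves on $Y\times Y$}
Let $\xi_1,\xi_2$ be the two pull-backs of $\xi$. For $T\in\End(J)\otimes\R$, let $\cP_T$ be the pull-back of the Poincar\'e bundle, with its canonical metric, whose height is $\langle Ty_1,y_2\rangle$. Let $\dagger$ be the Rosati involution and put
$$(T,T')=\Tr(TT'^\dagger\mid H^1(Y)),\qquad\|T\|^2=(T,T).$$
The geometric intersection number $\cP_T\cdot\cP_{T'}$ is $-(T,T')$. A curve $C$ of degrees $e_1,e_2$ over the two factors is numerically equivalent to $e_2\xi_1+e_1\xi_2-\cP_C$. For Hecke curves this holds in $\mathrm{Pic}\otimes\Q$.

\begin{lema}\label{hecke}
Let $C,C'$ be Hecke curves of degrees $c,c'\le D^3$. Let $E(C,C')$ be $(C,C')$ if $C\ne C'$, and $(C,C)-2gc$ if $C=C'$. Then $E(C,C')\le2cc'$ and
$$|E(C,C')|\la D\sqrt{cc'}+cc',\qquad\sum_{\gamma\in G}|E(\gamma\circ C,C')|\la D^{3/2}cc'.$$
In particular $\|Z\|^2\le2gS_2(Z)+2S_1(Z)^2$ for an effective cycle $Z$.
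\end{lema}

{\em Proof. } Assume first that $C'$ is the diagonal $\Delta\ne C$, allowing $c\le D^6$. Then $E=2c-C\cdot\Delta$. The points of $C\cap\Delta$ correspond to $\Gamma$-conjugacy classes of elliptic elements of $\Gamma\beta\Gamma$, and the branches are transversal. The trace $t$ of such an element satisfies $t^2<4mD'$ and $D'\mid t$. By Eichler's theory of optimal embeddings, $\cO$ contains $\la n\sqrt{mD'}$ classes with given norm $mD'$ and trace $t$. Summing over $t$ gives the last estimate.

For a single curve, $t$ is determined up to sign modulo each $p\mid D_1$. This leaves $\la1+\sqrt{mD'}/D$ values. Moreover, conjugation by $G$ moves $\Gamma\beta\Gamma$ through $\gap D'$ double cosets, which share the classes equally. Hence $C\cdot\Delta\la D\sqrt m+m$.

In general, write $C\circ C'^\dagger=\sum k_iC_i$. The diagonal occurs only if $C=C'$, and then with multiplicity $c$. The relation $T_mT_{m'}=\sum_{k\mid(m,m')}kT_{mm'/k^2}$ gives $\sum k_i\sqrt{\deg C_i}\la\sqrt{cc'}$, while $\sum k_i\deg C_i=cc'$. Apply the first case to each $C_i$. $\Box$

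\vspace{0.2cm}

The next proof combines an idea of Kenku and Momose \cite{KM} with one of Edixhoven \cite{Ed}.

\begin{lema}\label{other}
Let $C\subset Y\times Y$ be an irreducible curve which is not a Hecke curve of degree less than $g$. Then $\|C\|^2\le\Lambda e_1e_2$.
\end{lema}

{\em Proof. } We may assume that $C$ is not a fibre. By adjunction and Riemann--Hurwitz,
$$\|C\|^2\le2e_1e_2+(2g-2)\min(e_1,e_2).$$
So it suffices to show that $C$ is a Hecke curve unless $e_1\gap g$.

Let $\ell\ll\log D$ be the least prime not dividing $D$. The correspondence $S=T_\ell^2$ preserves $Y$. Let $w=\prod_p(1+\gamma_p)$, where $\gamma_p$ generates $G_p$. Then $w$ kills the CM part of $J$. On the remaining part $S$ commutes with all geometric endomorphisms. Indeed, by Ribet's theorem \cite{Ri}, two non-CM forms with a common geometric factor are twists of each other, here by a quadratic character unramified at $\ell$.

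Put $Z=w\circ C$. Then $S\circ Z$ and $Z\circ S$ induce the same endomorphism of $J$, so that
$$SZ(y)+ZS(y')\sim ZS(y)+SZ(y')\quad\text{for all }y,y'.$$
These divisors have degree $\la e_1$, and the gonality of $Y$ is $\gg g$ by \cite{Ab}. Unless $e_1\gap g$ they are equal. As there are no fibre components, $S\circ Z=Z\circ S$. Hence $S^k\circ Z=Z\circ S^k$ for all $k$.

Let $\mathcal C\subset\cH^2$ be an analytic component of the preimage of $C$. Let $I$ be its stabilizer in $\mathrm{PSL}_2(\R)^2$, and $I_0\subset I$ its stabilizer in $(\Gamma/\{\pm1\})^2$. For each $k$ choose a primitive $\beta_k$ of norm $\ell^{2k}$ occurring in $S^k$. By the last identity, $(\beta'_k,\beta_k)\mathcal C$ lies above $Z$ for some $\beta'_k\in B^*$. The components above $Z$ form finitely many $\Gamma^2$-orbits. So $I$ contains an $\ell$-adically unbounded set of rational elements, and $[I:I_0]=\infty$.

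Since $I_0$ acts cocompactly on $\mathcal C$, the closed group $I$ is not discrete. Its Lie algebra is normalized by $I_0$, whose two projections are lattices, and it contains neither factor. It is therefore the graph of an automorphism of $\mathfrak{sl}_2(\R)$. The only orbit of such a group in $\cH^2$ of real dimension at most two is the graph of an isometry. So $\mathcal C$ is such a graph. The isometry commensurates $\Gamma$, and hence comes from $B^*$. $\Box$

\section{An equivariant Vojta inequality}\label{voj}

Let $T\in\End(J)\otimes\R$ commute with $G$, and let $d_1,d_2>0$ satisfy
\begin{equation}\label{big}
d_1d_2\ge4\Lambda\|T\|^2.
\end{equation}
Put $W=d_1\xi_1+d_2\xi_2$ and $V=V(T)=W-\cP_T$.

\begin{lema}\label{nef}
There are invariant cycles $N$ and $N'$, supported on curves of degree less than $g$, with the following properties.
\begin{enumerate}
\item[(i)] $N$ is effective, $\frac14W-\cP_{T-N}$ is geometrically nef, and $(T-N,C)>0$ for $C$ in the support of $N$.
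\item[(ii)] Both classes $\frac14W\pm\cP_{T-N'}$ are geometrically nef.
\item[(iii)] For $Z=N$ and $Z=N'$ we have $\|T-Z\|\le\|T\|$ and
$$S_1(Z)\le2\|T\|^2/(d_1+d_2)\le\min(d_1,d_2)/8.$$
\end{enumerate}
\end{lema}

{\em Proof. } Let $d=(d_1+d_2)/4$. Minimize the convex function $\|T-Z\|^2+2dS_1(Z)$ among effective cycles (for $N$) or among all cycles (for $N'$) with the stated support. By averaging, we may take the minimizers invariant. Comparison with $Z=0$ gives (iii). For a Hecke curve $C$ of degree less than $g$, minimality gives $(T-N,C)\le d\deg C$, with equality on the support of $N$, and $|(T-N',C)|\le d\deg C$. So the classes are nonnegative on $C$. On all other curves they are nonnegative by Lemma \ref{other}, (\ref{big}) and Cauchy--Schwarz. $\Box$

\vspace{0.2cm}

Whenever we take sections, we first replace real coefficients by nearby rational ones. This is harmless, since we only use ampleness and inequalities with room to spare. For $k$ large and divisible, let $E_k=H^0(Y\times Y,kV)$ with its supremum norms. In computing arithmetic degrees we may replace these by Hermitian norms, with an error $o(k^3)$.

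Put $e=(d_1+d_2)\xi^2=V\cdot\xi_1\cdot\xi_2$. Since the $\xi_i$ are nef, computing this intersection number with a nonzero $s\in E_k$ gives $-\sum_v\log\|s\|_v\le ke$. By Minkowski's theorem,
\begin{equation}\label{mink}
\adeg E'\le ke\dim E'+o(k^3)\quad\text{for all subspaces }E'\subset E_k.
\end{equation}

\begin{defn}
The defect of $V$ is $\df(V)=\limsup_k k^{-3}(ke\dim E_k-\adeg E_k)\ge0$.
\end{defn}

We show, by the method of slopes \cite{Bs}, that a correlated pair of points makes the defect large. We then bound the defect from above.

\begin{prop}\label{jets}
Assume $\|T\|\le D^2$. Let $y_1,y_2\in Y(\qbar)$, with $y_2$ not CM, and let $h_i\ge|y_i|^2+\Lambda$. Let $m_0$ be the multiplicity of $N$ at $(y_1,y_2)$. Suppose that $\langle Ty_1,y_2\rangle\ge\kappa$, where
$$\kappa\ge c_0\Big(1+\frac{d_1h_1+d_2h_2}{g}\Big),\qquad 16m_0h_1\le\kappa\le d_1h_1,\qquad n\kappa\le d_2h_2,$$
and $c_0$ is a large constant. Then $n\kappa^3\ll h_1h_2\df(V)$.
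\end{prop}

{\em Proof. } Put $a_i=\kappa/8h_i$. At each point $Q_\gamma=(\gamma y_1,\gamma y_2)$, take local coordinates $z_1,z_2$ on the two factors. Consider the Taylor coefficients of order $(i_1,i_2)$ with $i_1<ka_1$ and $i_2<ka_2$.

We first count the independent ones. By Lemma \ref{nef}, $V-N-\frac12W$ is ample, so its $k$-th multiple has a section $s_0$ vanishing at no $Q_\gamma$. The points $\gamma y_2$ are distinct, $a_1\le d_1/8$ and $na_2\le d_2/8$. By Riemann--Roch on $Y$, the coefficients of a section of $kW/2$ can therefore be prescribed arbitrarily. Multiply by $s_0$ and by the equation of $kN$. Modulo $z_2$ the latter is a unit times $z_1^{km_0}$, and $m_0\le a_1/2$. So the coefficient map on $E_k$ has rank at least $(\frac12+o(1))nk^2a_1a_2$.

Order the coefficients lexicographically at each $Q_\gamma$ in turn, and filter $E_k$ by their successive vanishing. A nonzero graded piece maps isomorphically to the fibre of $V^k\otimes\omega_Y^{i_1}\otimes\omega_Y^{i_2}$ at $Q_\gamma$. We bound this map by Cauchy's inequality, with the Petersson metric on $\omega_Y$.

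At a finite place we use the product of the two residue discs on a regular semistable model. There $V$ has a frame of constant norm, by the theory of N\'eron models. At an infinite place we use discs of radius $D^{-2}$. In a suitable frame, the logarithm of the metric of $V$ is a Hermitian form of size $O((d_1+d_2)/g+\|T\|)$ in the abelian integrals. These have bounded derivative, as the Bergman kernel is bounded. By Lemma \ref{green}, after enlarging $\Lambda$, the graded piece has degree at most
$$kh_V(Q_\gamma)+i_1h_1+i_2h_2+O(k+k(d_1+d_2)/g).$$
Since $T$ commutes with $G$, $h_V(Q_\gamma)\le-\kappa+(d_1h_1+d_2h_2)/2g$. So this degree is at most $-k\kappa/2$. Applying (\ref{mink}) to the kernel of the coefficient map, we get $\df(V)\ge n\kappa a_1a_2/4$. $\Box$

\vspace{0.2cm}

By Zhang's inequality on successive minima \cite{Zh2}, there is a sequence of distinct points $u_i\in Y(\qbar)$ with $\limsup h_\xi(u_i)\le\xi^2$. Hence $\limsup|u_i|^2\le2\Lambda$. Fix such a sequence and put
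$$H(T)=\limsup_i\,(|Tu_i|^2+|T^\dagger u_i|^2).$$

\begin{prop}\label{defect}
\begin{enumerate}
\item[(i)] If $V(T)$ and $V(-T)$ are geometrically ample, then
$$\df(V)\ll(d_1+d_2)(\tau d_1d_2+H(T)).$$
\item[(ii)] If $T=-Z$ for an effective cycle $Z$ with $S_1(Z)\le\min(d_1,d_2)$, then
$$\df(V)\ll\tau\big((d_1+d_2)d_1d_2+g^2S_3(Z)\big).$$
\end{enumerate}
\end{prop}

{\em Proof. } (i) Although the metric of $V$ need not be semipositive, we claim that
\begin{equation}\label{HS}
\adeg E_k\ge k^3V^3/6+o(k^3).
\end{equation}
Let $u=d_1/g$. The bundle $\mathcal A$ with height $|uy_1-T^\dagger y_2|^2/2u$ is nef, and $V=\mathcal A+p_2^*\mathcal M$ for an integrable bundle $\mathcal M$ on $Y$. Both sides of (\ref{HS}) change equally when a constant is added to the metric, and both pass to the limit under approximation. So we may assume that $\mathcal M$ is given by a model $\mathcal Y$ and smooth metrics.

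Choose a finite morphism $\mathcal Y\to\mathbb P^1$ over the ring of integers \cite{CMPT}. Give $\cO(1)$ the canonical metric of the Latt\`es map of an elliptic curve with good reduction everywhere, and let $\mathcal F$ be its pull-back. Then $\mathcal F$ is nef and relatively ample, and $\mathcal F^2=0$. Its curvature is strictly positive outside finitely many points. Near those points we make $\mathcal M$ flat, by an arbitrarily small change with bounded curvature. For large $a$, after adding a constant, $\mathcal L=V+\mathcal N$ is nef, where $\mathcal N=ap_2^*\mathcal F$. Yuan's inequality \cite[Theorem 2.2]{Yu1} gives $\adeg E_k\ge k^3(\mathcal L^3-3\mathcal L^2\mathcal N)/6+o(k^3)$. As $\mathcal L\mathcal N^2=\mathcal N^3=0$, this is (\ref{HS}).

Thus $0\le\df(V(\pm T))\le ed_1d_2-V(\pm T)^3/6$. Add these two inequalities. The odd powers of $\cP_T$ cancel and $W^3\ge0$, so
$$\df(V)\le2ed_1d_2-W\cdot\cP_T^2=2ed_1d_2+d_1\,\xi\cdot\Theta_T+d_2\,\xi\cdot\Theta_{T^\dagger}.$$
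Here $\Theta_T$ is the nef bundle on $Y$ with height $|Ty|^2$, and the equality is the Faltings--Hriljac formula along the fibres. The degree of $\Theta_T$ is $q=\|T\|^2\le d_1d_2$. Zhang's inequality gives
$$2q\,\xi\cdot\Theta_T\le(q\xi+\Theta_T)^2\le4q(q\xi^2+H(T)),$$
and likewise for $T^\dagger$. This proves (i).

(ii) Let $d=d_1+d_2$ and $W'=W+S_1(Z)(\xi_1+\xi_2)$. Then $E_k$ is the subspace of $H^0(kW')$ of sections vanishing on $kZ$. Since $W'$ is nef, $\adeg H^0(kW')\ge o(k^3)$.

On a fibre $\{y_1\}\times Y$, a section $s$ of $kW'$ has $O(kd)$ zeros $z$, and
$$\log\|s\|_v(y_1,y_2)=c-\sum_zg_v(z,y_2),\qquad c\le\log\sup\|s\|_v.$$
If we omit some of the zeros, the right side is still at most $\log\sup\|s\|_v+O(kdb_v)$. We use this twice.

First omit the zeros on $kZ$. By (\ref{adm}) and Lemma \ref{heights}, the metric on $\cO(Z)$ defined by the Green functions is at distance $O(d\tau)$ from that of $W'-V$. So passing from the norms of $W'$ to those of $V$ lowers $\adeg E_k$ by at most $O(k^3\tau d\,d_1d_2)$.

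Next, filter $H^0(kW')/E_k$ by the order of vanishing $j<km_C$ along each $C$ in turn. By Lemma \ref{heights} (i), the leading term is a section of $b\xi_2$ on the normalization of $C$, with $b\ll kd+jg$. Omitting the $j$ zeros at $y_2$, we see that the logarithms of the norms of this map add up to at most $O(b\tau)$. As in (\ref{mink}), subspaces of these sections have slope at most $b\xi^2+o(k)$. Their dimension is at most $b\deg C+1$. So the quotient has degree
$$\ll\tau\sum_C\sum_{j<km_C}(kd+jg)^2\deg C\ll k^3\tau\big(d^2S_1(Z)+g^2S_3(Z)\big),$$
up to $o(k^3)$. Since $dS_1(Z)\le2d_1d_2$, (ii) follows. $\Box$

\vspace{0.2cm}

From now on $\eta=10^{-3}$ and $\delta=\eta/25$. Our first application concerns two points of the same large height.

\begin{teor}\label{equal}
Let $Z$ be an effective invariant cycle with
\begin{equation}\label{short}
m_C\deg C\la1,\qquad\sum m_C\la1,\qquad S_1(Z)\la D.
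\end{equation}
Let $y,y'$ be non-CM points with $|y|^2=|y'|^2=h\ge D^{1+\delta}$. Then $\langle Zy,y'\rangle\ge-D^{-\delta/4}h$.
\end{teor}

{\em Proof. } Take $T=-Z$, $d_1=d_2=D^{4/3}$, $h_1=h_2=2h$ and $\kappa=D^{-\delta/4}h$. We have $S_2(Z),S_3(Z)\la1$ and $\sum m_C\sqrt{\deg C}\la D^{1/2}$. So $\|Z\|^2\la D^2$, (\ref{big}) holds, and $S_1(N)\la D^{2/3}$.

The point $(y,y')$ lies on at most one Hecke curve $C_0$. If $m_0>0$, then $(Z+N,C_0)<0$ by Lemma \ref{nef}. Lemma \ref{hecke} then gives $gm_0\la D^{5/3}$, that is, $m_0\la D^{-1/3}$. If the claim were false, Propositions \ref{jets} and \ref{defect} (ii) would give $D^{1-3\delta/4}h\la\df(V)\la D^2$. This is impossible. $\Box$

\vspace{0.2cm}

The second application is the central estimate of the paper.

\begin{teor}\label{anchor}
Let $x\in Y(\qbar)$ have CM by $\cO_M$, let $P\in Y(\qbar)$ be a non-CM point, and let $h=\max(|P|^2,D)$. If $T$ commutes with $G$, $\|T\|^2\le g$ and $H(T)\le D^\eta$, then
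$$\langle Tx,P\rangle\le3D^{-\eta}\sqrt h.$$
\end{teor}

{\em Proof. } Put $\kappa=D^{-\eta}\sqrt h$, $h_1=2\Lambda$ and $h_2=2h$. No Hecke curve passes through $(x,P)$, so $m_0=0$ throughout. Proposition \ref{jets}, with $\kappa$ or $\kappa/2$, will in each case yield
\begin{equation}\label{gain}
\df(V)\gap D^{1-3\eta}\sqrt h.
\end{equation}

Take $d_1=D^{1-6\eta}\sqrt h$ and $d_2=5\Lambda g/d_1$. By Lemma \ref{nef} we can write $T=T_0+N'$, with $V(\pm T_0)$ ample and
$$S_1(N')\la D^{1+6\eta}/\sqrt h\le D^{1/2+6\eta}.$$
Let $Z^+$ and $Z^-$ be the positive and negative parts of $N'$. We claim that $S_2(N')\ll1$. Indeed, $\|N'\|^2\le4g$, so
$$2gS_2(N')\le4g+\sum|m_Cm_{C'}E(C,C')|.$$
The curves of degree at most $D^{1/10}$ form $\la D^{1/10}$ classes under $C\mapsto\gamma\circ C$. By the last estimate of Lemma \ref{hecke}, pairs of such curves contribute $\la D^{1.8}S_2(N')$. For the other pairs $|E(C,C')|\la D^{0.95}cc'$, and they contribute $\la D^{0.95}S_1(N')^2=o(g)$. This proves the claim. We now treat the three parts of $T$.

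{\em The part $T_0$.} By Lemma \ref{heights} (iv), $H(Z^\pm)\la1$. So $H(T_0)\ll D^\eta$, and Proposition \ref{defect} (i) gives $\df(V(T_0))\la D^{1-5\eta}\sqrt h$. The numerical conditions of Proposition \ref{jets} hold, but (\ref{gain}) does not. Hence $\langle T_0x,P\rangle\le\kappa$.

{\em The part $Z^+$.} By Lemma \ref{heights} (iii), $\langle Z^+x,P\rangle\ll S_1(Z^+)h/g=o(\kappa)$.

{\em The part $Z^-$.} Suppose that $-\langle Z^-x,P\rangle\ge\kappa$. We spread out $Z^-$ by means of the endomorphisms of $x$. Let $U=D^{0.55}$. A prime $\ell\in[U,2U]$, $\ell\nmid D$, which is the norm of an element of $\cO_M$ gives an invariant Hecke curve $C_\ell$ of degree $\ell+1$ through $(x,x)$. In $Z^-$, replace each $C$ by the average of $C\circ C_\ell$ over the $\gg U/\log D$ such primes which do not divide the level of $C$. Call the result $Z$. Each of its curves arises in $O(\log D)$ ways, so
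$$S_1(Z)\la D^{1.55+6\eta}/\sqrt h,\qquad S_2(Z)\la1,\qquad S_3(Z)\la D^{-0.55},\qquad\|Z\|^2\le D^{2.12}.$$
The divisor $Z(x)-Z^-(x)$ is effective. Hence $-\langle Zx,P\rangle\ge\kappa-O(S_1(Z)h/g)\ge\kappa/2$.

Now apply our results to $-Z$, with $d_1=D^{0.6}\sqrt h$ and $d_2=D^{1.6}/\sqrt h$. All the hypotheses of Propositions \ref{jets} and \ref{defect} (ii) hold. The latter gives
$$\df(V)\la D^{0.8}\sqrt h+D^{1.45}\ll D^{0.95}\sqrt h,$$
which contradicts (\ref{gain}). $\Box$

\section{Heegner points}\label{hee}

Let $\tilde J$ be the Jacobian of $\tilde Y$. As before, we regard points of $\tilde Y$ as vectors in $\tilde J(\qbar)\otimes\C$, with the Hermitian height pairing. This space is the orthogonal sum of its eigenspaces for $\lambda\in\Sigma$. Subscripts will denote orthogonal projections. We assume, as we may, that the sequence $u_i$ was chosen so that all the limits $H_\lambda=\lim|(u_i)_\lambda|^2$ exist.

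Let $x\in\tilde Y(\qbar)$ have CM by $\cO_M$. The action of $\cO_M$ on $A[\gp]$ gives isomorphisms $j_p:\cO_M/p\to k_p$ for $p\mid D_1$. We call $j=(j_p)$ the {\em orientation} of $x$. Every orientation occurs, because the Atkin--Lehner involution $w_p$ of $X_D$ conjugates $j_p$ and fixes the other components of $j$. By the theory of complex multiplication, $x$ is defined over the ring class field $M'$ of conductor $D_1$, and the Artin symbols act by
\begin{equation}\label{CM}
\sigma_{(\psi)}x=j(\psi)x,\qquad\sigma_{\mathfrak q}x=w_qx\quad(q\mid D_0,\ q\cO_M=\mathfrak q^2).
\end{equation}

Let $\cG$ be the stabilizer of $x$ in $G_M\times\tilde G\times\langle w_q\rangle$, with $q$ as in (\ref{CM}). Consider pairs $\mu=(\lambda,\chi)$, where $\chi$ is a character of $\Gal(M'/M)$. We call $\mu$ {\em admissible} if the character which it defines on $\cG$ is trivial. There are at most $h_M$ admissible pairs above each $\lambda$, and $x=\sum x_\mu$. Here and below, sums over $\mu$ run over admissible pairs.

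Let $L(\mu,s)$ be the $L$-function of $\pi$ over $M$ twisted by $\chi^{-1}$, with centre $s=1$. By (\ref{CM}), admissibility implies that at every $p\mid D$ the eigenform transforms under $M_p^*$ by the character matching $\chi$. So all the local toric periods are nonzero, and by the criterion of Tunnell and Saito the sign of $L(\mu,s)$ is $-1$. Put $L'_\mu=L'(\mu,1)$. We need two theorems.

The first is the Gross--Zagier formula of Yuan, Zhang and Zhang \cite[Theorem 1.2]{YZZ}. Up to a constant depending on $M$, it expresses $|x_\mu|^2$ as $L'_\mu/(\mathrm{vol}(\tilde Y)L(1,\pi,\mathrm{ad}))$ times the normalized local toric periods. These are $1$ outside $D\,\mathrm{disc}(M)$. At the remaining primes they lie between two positive constants, since the vector is either spherical or an eigenvector of a compact torus. Also $L(1,\pi,\mathrm{ad})=D^{o(1)}$ (cf.\,\cite{HL}). Therefore $L'_\mu\ge0$ and
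\begin{equation}\label{GZ}
|x_\mu|^2=D^{o(1)}L'_\mu/g.
\end{equation}

The second is Nekov\'a\v r's form of Kolyvagin's theorem \cite[Theorem 3.2]{Ne}: if $\pi$ has no CM and $x_\mu\ne0$, the $\mu$-eigenspace of $\tilde J(M')\otimes\C$ is a line. Hence
\begin{equation}\label{Ko}
|\langle x_\mu,P_\mu\rangle|=|x_\mu|\,|P_\mu|\quad\text{for all $P$, if $\pi$ has no CM.}
\end{equation}

For the rest of this section $P\in\tilde Y(\qbar)$ is any non-CM point, and $h=\max(|P|^2,D)$.

\begin{prop}\label{moments}
\begin{enumerate}
\item[(i)] $\sum(L'_\mu)^2|P_\mu|^2\la h$.
\item[(ii)] If $|P|^2\ge D^{1+\delta}$ and $\#(\cG P)\la1$, then $\sum L'_\mu|P_\mu|^2\gap h$.
\end{enumerate}
\end{prop}

{\em Proof. } Define operators $t_\ga$, multiplicative in the ideal $\ga$ of $\cO_M$, as follows. If $\ga$ is prime to $D$, let $t_\ga=T_{\N\ga}\sigma_\ga^{-1}$. If $\ga$ is a power of a ramified prime dividing $D$, let $t_\ga=1$. If $\ga$ is a positive power of an inert prime $p\mid D$, let $t_\ga$ be $p+1$ times the average over $G_p$ (where $G_p=1$ for $p\mid D_0$). If $\epsilon$ is the quadratic character of $M$, then
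$$L(\mu,s)=L(2s-1,\epsilon)\sum_\ga\mu(t_\ga)\N\ga^{-s}.$$
Away from $D$ this is the usual Rankin--Selberg identity. At a prime $\mathfrak q$ above $p\mid D$, admissibility shows that the Euler factor is $(1-\N\mathfrak q^{-s})^{-1}$ if $\pi_p$ is special and $(1+p^{1-2s})^{-1}$ otherwise, in agreement with the formula. In both cases the local conductor is $\mathfrak q$. So the conductor over $\Q$ is $Q^2$, with $Q\asymp D$ independent of $\mu$.

The functional equation gives $L'_\mu=\sum_\ga\mu(t_\ga)F(\N\ga)/\N\ga$, where
$$F(m)=\frac1{\pi i}\int_{(2)}L(1+2s,\epsilon)\Gamma(1+s)^2\Big(\frac Q{4\pi^2m}\Big)^s\frac{ds}{s^2}.$$
Moving the contour, $F(m)=2L(1,\epsilon)\log(Q/m)+O(1)$ for $m\le Q$, and $F(m)\ll(Q/m)^{10}$ for $m\ge Q$. Thus $F(m)<0$ only if $m\gg D$, and the terms with $\N\ga>D^2$ are negligible.

The vector $P^\natural=\sum P_\mu$ is the average of the orbit $\cG P$. By (\ref{CM}), Artin symbols of ideals in the same class act on $P^\natural$ in the same way, up to an element of $\tilde G$. Separate the term $\ga=(1)$, and group the others by ideal class and by the sign of $F$. Up to a negligible error, $\sum L'_\mu P_\mu-F(1)P^\natural$ is then a sum of $O(1)$ averages of vectors $(Z^+-Z^-)y$. Here $y$ is a non-CM point with $|y|=|P|$, and $Z^\pm$ are nonnegative combinations of operators $aT_m$, $a\in\tilde G$.

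Identify the components of $\tilde Y$ with $Y$ by means of $\tilde G$. Between any two components, $Z^\pm$ become effective invariant cycles. A Hecke curve of level $m$ occurs in $t_\ga$ only if $\N\ga/m$ is a square times a divisor of $D_0$, and then with coefficient $\la1$. It follows that $Z^\pm$ satisfy (\ref{short}), and that the coefficients of $Z^-$ are $\la D^{-1/2}$.

Part (i) now follows from Lemma \ref{heights} (iv). For (ii), let $y'\in\cG P$. Theorem \ref{equal} gives $\langle Z^+y,y'\rangle\ge-D^{-\delta/4}h$. The point $y'$ occurs on at most one branch of $Z^-(y)$, so Lemma \ref{heights} (iii) gives $\langle Z^-y,y'\rangle\le D^{-1/3}h$. Finally, Theorem \ref{equal} for the diagonal gives $|P^\natural|^2\ge h/\#(\cG P)-D^{-\delta/4}h$. Hence the term $F(1)|P^\natural|^2\gap h$ dominates. $\Box$

\begin{lema}\label{spread}
If $S\subset\Sigma$ is stable under complex conjugation and $\#S\la gD^{-\eta}$, then $\sum_{\lambda\in S}|P_\lambda|^2\la D^{-\eta/2}h$.
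\end{lema}

{\em Proof. } We may assume $P\in Y$. The left side is the height of $P$ for a nef $G$-invariant bundle $\Theta$ on $Y$, of degree $q\le2\#S$, with $\xi\cdot\Theta\le2g\xi^2\le2\Lambda$. Consider the bundles $\mathcal L_1=\Theta-q\xi$ and $\mathcal L_2=\sum_\gamma\cO(\gamma P)-n\xi$ of degree zero, with the admissible metrics on $\cO(\gamma P)$. We have $-\mathcal L_1^2\le4q\Lambda$, and $-\mathcal L_2^2=|\sum\gamma P|^2\ll nh$ by Lemma \ref{heights} (iii). By the Hodge index theorem, $|\mathcal L_1\cdot\mathcal L_2|\la\sqrt{qnh}$.

On the other hand, the integral of $g_v(P,\cdot)$ against the curvature of $\Theta$ is at least $-qb_v$. So
$$\mathcal L_1\cdot\mathcal L_2\ge n\big(h_\Theta(P)-qh_\xi(P)-q\tau-\xi\cdot\Theta\big).$$
Hence $h_\Theta(P)\la qh/g+1+\sqrt{qh/n}$. Since $g/n\la D\le h$, the lemma follows. $\Box$

\begin{prop}\label{upper}
$\sum|x_\mu|^2|P_\mu|^2\la D^{-\eta/4}h/g$.
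\end{prop}

{\em Proof. } Let $S$ be the set of $\lambda$ which have CM or satisfy $H_\lambda>D^\eta/g$. Since $\sum H_\lambda\le2\Lambda$, we have $\#S\la gD^{-\eta}$. By (\ref{GZ}), Cauchy--Schwarz, Proposition \ref{moments} (i) and Lemma \ref{spread}, the pairs above $S$ contribute $\la D^{-\eta/4}h/g$.

Let $\sigma\in\Gal(M'/M)$ and $c_\lambda=\langle(\sigma x)_\lambda,P_\lambda\rangle$. Translating by $\tilde G$ does not change $|c_\lambda|$, so we may assume that $\sigma x$ and $P$ lie on $Y$. Unless all $c_\lambda$ with $\lambda\notin S$ vanish, take the element of the real Hecke algebra whose eigenvalues are $0$ on $S$ and $r\bar c_\lambda$ outside $S$, where $r>0$ and $2r^2\sum_{\lambda\notin S}|c_\lambda|^2=g$. Restricting it to $J$ and projecting back to $J$, we obtain an operator $T$ which commutes with $G$ and has $\|T\|^2\le g$ and $H(T)\le D^\eta$. Theorem \ref{anchor} gives
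$$\sum_{\lambda\notin S}|c_\lambda|^2\ll D^{-2\eta}h/g.$$
The average of $|c_\lambda|^2$ over $\sigma$ is the sum of $|\langle x_\mu,P_\mu\rangle|^2$ over the $\mu$ above $\lambda$. We conclude by (\ref{Ko}). $\Box$

\begin{cor}\label{sieve}
We have
$$\sum_{a\in\tilde G}\ \sum_{m\le D,\ (m,D)=1}\frac1m|\langle aT_mx,P\rangle|^2\la D^{-\eta/4}h.$$
\end{cor}

{\em Proof. } Put $c_{\pi,\theta}=\langle x_\lambda,P_\lambda\rangle$, so that $\sum|c_{\pi,\theta}|^2\la D^{-2-\eta/4}h$ by Proposition \ref{upper}. By orthogonality of the characters of $\tilde G$, it suffices to prove the following large sieve inequality for each $\theta$:
$$\sum_{m\le D,\ (m,D)=1}\frac1m\Big|\sum_\pi c_{\pi,\theta}\,a_\pi(m)\Big|^2\la D\sum_\pi|c_{\pi,\theta}|^2.$$

The vectors of $\pi$ of full level $D$ form an irreducible representation $\rho$ of $\GL_2(\Z/D)$, which depends only on $\theta$. So each $\pi$ gives a cusp form $f_\pi=\sum v_\pi(m)e^{2\pi imz/D}$ of weight two for $\mathrm{SL}_2(\Z)$, with values in the dual of $\rho$. These forms are mutually orthogonal. By uniqueness of Whittaker vectors, we can normalize them so that $v_\pi(m)=a_\pi(m)v_m$ for $(m,D)=1$, where $v_m$ is a unit vector independent of $\pi$. For $p\mid D$ and $p\nmid m$, the vector $v_\pi(p^km)$, $k\ge1$, is zero if $\pi_p$ is supercuspidal, and has length $\sqrt{p+1}\,\|v_\pi(m)\|$ if $\pi_p$ is special. Hence $\|v_\pi(m)\|^2\la m\,d(m)^2$, where $d$ is the divisor function.

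The standard fundamental domain lies in $\mathrm{Im}\,z\ge\sqrt3/2$, so Parseval's identity bounds the square of the Petersson norm of $f_\pi$ by $D^{2+o(1)}$. The part $\mathrm{Im}\,z\ge1$ of that domain shows that the square of the norm of $\sum c_{\pi,\theta}f_\pi$ is $\gg D$ times the left side of the inequality. $\Box$

\section{Proof of the main results}\label{last}

Assume that $(K,D)$ has an auxiliary prime and that $A$ defines a non-CM point of $X_D(K)$. Let $M$ and $j=(j_p)$ be given by Proposition \ref{type}, and let $P\in\tilde Y(\qbar)$ lie above this point.

\begin{prop}\label{large}
$|P|^2\ge D^{1+\delta}$.
\end{prop}

{\em Proof. } Suppose not. We show that $P$ meets more CM points than Corollary \ref{sieve} allows. Let $U=D^{1-3\delta}$. There are $\gg U^2/\log D$ primes $\gl$ of $K$ above completely split primes $\ell\le U^2$, $\ell\nmid6D$. For each one choose a generator $\psi$ of $\N_{K/M}\gl$, and let $\phi$ and $t$ be as in Section \ref{can} (b).

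{\em Step 1: for most $\gl$ we have $\Q(\phi)=M$.} By Proposition \ref{type}, $t\equiv\Tr(\zeta\psi)$ mod $D_1$ for some $\zeta\in\cO_M/D_1$ with $\zeta^{12}=1$. There are $\la1$ such $\zeta$, so we may discard those which occur for fewer than $U^2D^{-\delta}$ primes.

For each remaining $\zeta$, the congruence defines a lattice of pairs $(\psi,t)$ of rank three and covolume $\asymp D$. If $r_1\le r_2$ are its first two minima, it has
$$\ll U+U^2/r_1r_2+U^3/D$$
points of length $O(U)$. Hence $r_1r_2\ll D^\delta$. Let $(\psi_1,t_1)$ and $(\psi_2,t_2)$ attain these minima. Vectors outside their plane have length $\gg D^{1-\delta}$, so all our pairs $(\psi,t)$ lie in that plane. There are too many of them for the $\psi$ to lie on a line. Thus $t=\Tr(b\psi/a)$, where
$$a=\psi_1\bar\psi_2-\bar\psi_1\psi_2\ne0,\qquad b=t_1\bar\psi_2-t_2\bar\psi_1.$$
Now $a\zeta\equiv b$ mod $D_1$ and $|a|,|b|\ll D^\delta$. So $a^{12}=b^{12}$. Thus $b/a$ is a unit of $\cO_M$, and $b\psi/a$ is a root of $X^2-tX+\ell$.

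{\em Step 2: $P$ meets CM points at these primes.} The reduction of $A$ at $\gl$ is ordinary. Its $\cO$-linear endomorphisms form an order of $M$ containing $\phi$, whose conductor $f\le2U$ is prime to $\ell D$. Choose representatives for the $\la1$ orbits of $\tilde G$ on the points with CM by $\cO_M$. Taking the Serre--Tate lift, we see that at a place $v$ above $\gl$ the point $P$ meets $aT_fx'$, for some $a\in\tilde G$ and some representative $x'$.

Let $j'$ be the orientation of $x'$. The Frobenius endomorphism is $\psi$ times a unit, and it acts on $A[\gp]$ through $j'_p$. So $j'_p(\psi)^{12}=j_p(\psi)^{12}$, and the product $d$ of the primes with $j'_p\ne j_p$ divides $\psi^{12}-\bar\psi^{12}$. For given $d$, this confines $\psi$ to $\la1$ lattices of index at least $d$, and leaves $\la U+U^2/d$ possibilities. We may therefore discard the primes $\gl$ for which $d>D^\delta$.

Conjugating by $G_K$ and using (\ref{CM}), we see that $P$ meets a translate of $T_fx'$ at every place above $\gl$. The element $a$ varies only by $\tilde G[12]$ and by the factors of $\tilde G$ at $p\mid d$, so it takes $\la D^\delta$ values. All these points are defined over a field of bounded ramification above $\gl$. Hence the places above $\gl$ contribute $\gg\log\ell$ to the sum of the corresponding numbers $i(aT_fx',P)$.

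{\em Step 3: counting.} We have found a set of $\la U^2D^\delta$ triples $(a,f,x')$ over which $\sum i(aT_fx',P)\gap U^2$. By Lemma \ref{heights} (iii),
$$-\langle aT_fx',P\rangle\ge i(aT_fx',P)-D^{-2\delta+o(1)},$$
since $\deg T_f\la U$ and $|P|^2\le D^{1+\delta}$. So $\sum|\langle aT_fx',P\rangle|\gap U^2$. By Cauchy--Schwarz,
$$\sum\frac1f|\langle aT_fx',P\rangle|^2\gap UD^{-\delta}=D^{1-4\delta}.$$
Corollary \ref{sieve}, applied to each $x'$, shows that this sum is $\la D^{1+\delta-\eta/4}$. As $5\delta<\eta/4$, we have a contradiction. $\Box$

\vspace{0.2cm}

{\em Proof of Theorem \ref{crit}. } Keep the above assumptions, and let $x$ be a point with CM by $\cO_M$ and orientation $j$. By Proposition \ref{type} and (\ref{CM}), for each $\sigma\in G_K$ there is $a\in\tilde G$ with $\sigma x=ax$ and $\sigma P\in\tilde G[12]\,aP$. The stabilizer of $x$ in $\tilde G\times\langle w_q\rangle$ has bounded order. Hence $\#(\cG P)\ll\#\tilde G[12]\la1$.

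By Proposition \ref{large}, we can apply Proposition \ref{moments} (ii). Together with (\ref{GZ}), it gives
$$\sum|x_\mu|^2|P_\mu|^2\gap|P|^2/g.$$
For large $D$ this contradicts Proposition \ref{upper}. $\Box$

\vspace{0.2cm}

{\em Proof of Theorem \ref{main}. } We may assume that $K$ is Galois. For large $D$ there is an odd prime $p\mid D$ unramified in $K$. The Hecke character $\chi=(\frac{\N\,\cdot}p)$ of $K$ is nontrivial, and by (\ref{QRH}) and the explicit formula
$$\sum_{\N\gl\le X}\chi(\gl)\log\N\gl\ll X^{7/8}\log^2(pX).$$
Take $X=(\log D)^{20}$. Then $\gg X/\log X$ completely split primes $\ell\le X$ satisfy $(\frac\ell p)=(\frac{-1}p)$. One of them does not divide $6D$ and is auxiliary. So Theorem \ref{crit} applies.

The only constant in our arguments that could be ineffective is in the lower bound for $L(1,\pi,\mathrm{ad})$ when $\pi$ has CM, which involves Siegel's theorem. By (\ref{QRH}) it is effective as well. $\Box$

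\vspace{0.2cm}

{\em Proof of Corollary \ref{coleman}. } A surface as in (i) is isogenous over $K$ to one on which a maximal order acts. It gives a non-CM point of $X_D(K)$, so $D\le D(K)$. In (ii), this leaves finitely many $\cO$ up to isomorphism. By \cite[Lemma 2.3 and Corollary 2.4]{Ro}, $R$ is an order containing $\Z[\sqrt m]$ for some $m\mid D$, $m>1$. There are finitely many such orders. $\Box$

\begin{thebibliography}{CMPT}

\bibitem[Ab]{Ab} D. Abramovich, A linear lower bound on the gonality of modular curves, {\em Internat. Math. Res. Notices} (1996), 1005--1011.

\bibitem[Ar1]{Ar1} K. Arai, Points on Shimura curves rational over imaginary quadratic fields in the non-split case, arXiv:1411.1162.

\bibitem[Ar2]{Ar2} K. Arai, Non-existence of points rational over number fields on Shimura curves, arXiv:1409.3317.

\bibitem[Bo]{Bo} E. Bombieri, Effective Diophantine approximation on $\mathbb G_m$, {\em Ann. Scuola Norm. Sup. Pisa} {\bf 20} (1993), 61--89.

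\bibitem[Bs]{Bs} J.-B. Bost, Algebraic leaves of algebraic foliations over number fields, {\em Publ. Math. IH\'ES} {\bf 93} (2001), 161--221.

\bibitem[BFGR]{BFGR} N. Bruin, E. V. Flynn, J. Gonz\'alez, V. Rotger, On finiteness conjectures for endomorphism algebras of abelian surfaces, {\em Math. Proc. Cambridge Philos. Soc.} {\bf 141} (2006), 383--408.

\bibitem[CMPT]{CMPT} T. Chinburg, L. Moret-Bailly, G. Pappas, M. J. Taylor, Finite morphisms to projective space and capacity theory, {\em J. Reine Angew. Math.} {\bf 727} (2017), 69--84.

\bibitem[CT]{CT} Cureton, Thorner, A quasi-Riemann hypothesis for Dedekind zeta functions, preprint (2026), hexagon:2610.00200.

\bibitem[Ed]{Ed} B. Edixhoven, Special points on the product of two modular curves, {\em Compositio Math.} {\bf 114} (1998), 315--328.

\bibitem[GP]{GP} N. Garcia-Fritz, H. Pasten, Effective Mordell for curves with enough automorphisms, arXiv:2503.10443.

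\bibitem[HL]{HL} J. Hoffstein, P. Lockhart, Coefficients of Maass forms and the Siegel zero, with an appendix by D. Goldfeld, J. Hoffstein and D. Lieman, {\em Ann. of Math.} {\bf 140} (1994), 161--181.

\bibitem[Jo]{Jo} B. W. Jordan, Points on Shimura curves rational over number fields, {\em J. Reine Angew. Math.} {\bf 371} (1986), 92--114.

\bibitem[KM]{KM} M. A. Kenku, F. Momose, Automorphism groups of the modular curves $X_0(N)$, {\em Compositio Math.} {\bf 65} (1988), 51--80.

\bibitem[LV]{LV} E. Larson, D. Vaintrob, Determinants of subquotients of Galois representations associated with abelian varieties, {\em J. Inst. Math. Jussieu} {\bf 13} (2014), 517--559.

\bibitem[Li]{Li} B. Liu, Zero-free half-planes for Hecke $L$-functions over number fields and Quasi-Riemann Hypothesis, arXiv:2610.26835.

\bibitem[Ma]{Ma} K. Matsuda, Rational points and Brauer--Manin obstruction on Shimura varieties of level one classifying abelian varieties with quaternionic multiplication, arXiv:2407.06921.

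\bibitem[Mo]{Mo} F. Momose, Isogenies of prime degree over number fields, {\em Compositio Math.} {\bf 97} (1995), 329--348.

\bibitem[Ne]{Ne} J. Nekov\'a\v r, The Euler system method for CM points on Shimura curves, in {\em $L$-functions and Galois representations}, LMS Lecture Note Ser. {\bf 320} (2007), 471--547.

\bibitem[OA]{OA} OpenAI, The Quasi-Riemann Hypothesis: a zero-free half-plane $\mathrm{Re}\,s>7/8$, preprint (2026).

\bibitem[Pa]{Pa} P. Parent, Heights on square of modular curves, with an appendix by P. Autissier, arXiv:1606.09553.

\bibitem[PY]{PY} P. Parent, A. Yafaev, Proving the triviality of rational points on Atkin-Lehner quotients of Shimura curves, {\em Math. Ann.} {\bf 339} (2007), 915--935.

\bibitem[Ri]{Ri} K. Ribet, Twists of modular forms and endomorphisms of abelian varieties, {\em Math. Ann.} {\bf 253} (1980), 43--62.

\bibitem[Ro]{Ro} V. Rotger, Which quaternion algebras act on a modular abelian variety?, arXiv:math/0612731.

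\bibitem[RV]{RV} V. Rotger, C. de Vera-Piquero, Galois representations over fields of moduli and rational points on Shimura curves, {\em Canad. J. Math.} {\bf 66} (2014), 1167--1200.

\bibitem[Sk]{Sk} A. Skorobogatov, Shimura coverings of Shimura curves and the Manin obstruction, {\em Math. Res. Lett.} {\bf 12} (2005), 779--788.

\bibitem[Te]{Te} J. Teitelbaum, Geometry of an \'etale covering of the $p$-adic upper half plane, {\em Ann. Inst. Fourier} {\bf 40} (1990).

\bibitem[Tu]{Tu} G. C. Turcas, On Serre's uniformity question and the Bombieri--Lang conjecture, arXiv:2612.13015.

\bibitem[Vo]{Vo} P. Vojta, Siegel's theorem in the compact case, {\em Ann. of Math.} {\bf 133} (1991), 509--548.

\bibitem[Yu1]{Yu1} X. Yuan, Big line bundles over arithmetic varieties, {\em Invent. Math.} {\bf 173} (2008), 603--649.

\bibitem[Yu2]{Yu2} X. Yuan, Explicit Kodaira--Spencer map over Shimura curves, arXiv:2205.11334.

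\bibitem[YZZ]{YZZ} X. Yuan, S. Zhang, W. Zhang, {\em The Gross--Zagier formula on Shimura curves}, Ann. of Math. Studies {\bf 184}, Princeton, 2013.

\bibitem[Zh1]{Zh1} S. Zhang, Admissible pairing on a curve, {\em Invent. Math.} {\bf 112} (1993), 171--193.

\bibitem[Zh2]{Zh2} S. Zhang, Small points and adelic metrics, {\em J. Algebraic Geom.} {\bf 4} (1995), 281--300.

\bibitem[Zh3]{Zh3} S. Zhang, Gross--Schoen cycles and dualising sheaves, {\em Invent. Math.} {\bf 179} (2010), 1--73.

\end{thebibliography}

\end{document}
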